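\documentclass[a4paper]{jpconf}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\begin{document}
\title{Metric extendibility across cosmological milestones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Friedmann-Lema\^{i}tre-Robertson-Walker (FLRW) models with a generalised Puiseux expansion of the scale factor can be extended across the singular event. No symmetry or causality condition is imposed on the extension. A continuous extension exists exactly when the singularity is weak in Tipler's sense, and a Lipschitz extension exactly when it is weak in Kr\'olak's sense. In particular, the dust and radiation big bangs admit no continuous extension. The obstructions are derived for arbitrary scale factors, and the main one also applies to isotropic singularities without symmetry.
\end{abstract}

\section{Introduction}

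Dark energy has lengthened the list of events at which an FLRW universe may begin or end. The big rip \cite{caldwell} and sudden singularities \cite{barrow} now stand beside the big bang and the big crunch. Catto\"en and Visser \cite{visser} organised these ``cosmological milestones'' by a generalised Puiseux expansion of the scale factor. Fern\'andez-Jambrina and Lazkoz \cite{FL} then found which of them are strong in the senses of Tipler \cite{tipler} and Kr\'olak \cite{krolak}.

That classification measures curvature along geodesics. It does not decide whether the space-time can be continued, since a continuous metric may carry a strong singularity \cite{nolan}. To exclude a continuation one must deal with extensions that respect neither the symmetries nor the coordinates of the model.

Sbierski introduced methods for this problem in \cite{schw,proof}. He showed that big bangs with a particle horizon have no Lipschitz extension \cite{holonomy}. In the absence of a horizon, he excluded continuous extensions of closed models and of a class of open ones \cite{sbierski}, and Ling did so for a class of past-eternal flat models \cite{ling}. Milne-like and asymptotically de Sitter models, on the other hand, do extend continuously \cite{GL,GLQ}.

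The continuous case has remained open for big bangs with a particle horizon and for flat big bangs at finite time (see the survey in \cite{graf}). These include the standard dust and radiation models. The available results either require a symmetric extension \cite{GL,graf} or, for models without horizon, impose causality and non-accumulation conditions on it \cite{le}.

Here we decide both continuous and Lipschitz extendibility for every Puiseux milestone. Beyond that class, we give a necessary and sufficient condition for Lipschitz extendibility for every smooth scale factor, and one for continuous extendibility under the dominant energy condition. There are two new tools: an area estimate on null hypersurfaces, and a rigidity property of small diamonds which is uniform in their boost.

Section \ref{cones} constructs the extensions that exist, and section \ref{charts} describes an arbitrary extension near its boundary. Models without horizon are treated in section \ref{without}, and models with horizon in sections \ref{diamonds} and \ref{with}. Section \ref{lipschitz} deals with Lipschitz metrics. The classification is obtained in section \ref{strength} and compared with earlier work in section \ref{conclusions}.

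\section{Light cones and explicit extensions\label{cones}}

Let $M=(t_1,t_0)\times\Sigma$, with $t_0\le\infty$ and $\Sigma$ the simply connected complete three-space of curvature $k=-1,0,1$. For a smooth positive scale factor $a$, the metric is
\begin{equation}
g=a^2\left\{-d\xi^2+d\chi^2+S^2(\chi)\,d\omega^2\right\},\qquad d\xi=\frac{dt}{a},
\end{equation}
where $S(\chi)=\sinh\chi,\ \chi,\ \sin\chi$ respectively and $d\omega^2$ is the metric of the unit sphere. We study the future end $t\to t_0$. Big bangs follow by time reversal. We write $m$ for the Minkowski metric, $|\cdot|$ for Euclidean norm or volume in coordinates, and $C$ for positive constants.

An \emph{extension across $t_0$} is a smooth isometric embedding of $M$ into a four-dimensional Lorentzian manifold $(\tilde M,\tilde g)$ that contains a smooth timelike curve which is future-directed in $M$ up to its final point, this point lying outside $M$. The extension is called continuous or Lipschitz if $\tilde g$ is continuous or locally Lipschitz.

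The model \emph{has a horizon} if $\xi$ has a finite limit $\xi_0$ at $t_0$. Place the origin $\xi=\chi=0$ at any event, taking $\xi_0<\pi$ in a closed model with horizon. The future light cone of this event has areal radius $R$ and affine parameter $\lambda$ given by
\begin{equation}
R=a\,S(\xi),\qquad d\lambda=a^2d\xi .
\end{equation}
All limits and bounds on these quantities refer to $t\to t_0$.

Closed models without horizon will be excluded in section \ref{charts}. In every other model, the radii $R,R_*$ belonging to two vertices have a ratio with a positive finite limit, and $d(R_*/R)/d\lambda=\mathrm{const}/R^2$. The criteria below therefore do not depend on the vertex.

In these models the metric can be written near the end as
\begin{equation}\label{conformal}
g=F(\rho)^2\hat g ,
\end{equation}
with $\hat g$ smooth across $\rho=0$. If there is a horizon, take $\rho=\xi_0-\xi$ and $F=a$.

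If there is no horizon and $k\le0$, put $u=\xi-\chi$ and $v=\xi+\chi$. On the future $\{u>0\}$ of the origin define $z=(z^0,\mathbf z)$ by
\begin{equation}\label{z}
-z^0+|\mathbf z|=\Phi(u),\qquad -z^0-|\mathbf z|=\Phi(v),\qquad \mathbf z=|\mathbf z|\,\omega ,
\end{equation}
where $\Phi(s)=1/s$ for $k=0$ and $\Phi(s)=e^{-s}$ for $k=-1$. The image is a convex future set in the cone $\mathcal C=\{z^0<-|\mathbf z|\}$, and $t\to t_0$ corresponds to $\partial\mathcal C$. Substitution gives (\ref{conformal}) with $\hat g=m/\Theta^2$ and $\rho=-m(z,z)/\Theta$, where
\begin{equation}
\begin{array}{llll}
\Theta=-z^0,&\rho=1/\xi,&F=a\xi&\quad(k=0),\\
\Theta=1,&\rho=e^{-2\xi},&F=ae^{\xi}&\quad(k=-1).
\end{array}
\end{equation}

In each case $R/F$ is a smooth positive function of $\rho$ up to $\rho=0$, and $d\lambda$ is a constant multiple of $F^2d\rho$.

Suppose that $R$ has a positive finite limit. Then so has $F$, and we continue $F$ as a constant for $\rho\le0$. We attach to $M$ a small coordinate ball around a point of $\rho=0$ other than the vertex of $\mathcal C$. The result is Hausdorff, because sequences with $\rho\to0$ do not converge in $M$. This is a continuous extension, and it is Lipschitz if $dR/d\lambda$ is bounded. For models without horizon, it is the construction of \cite{GL,GLQ}.

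\section{Causal structure of an extension\label{charts}}

For models with horizon we shall need only the following structure. A globally hyperbolic space-time $(M,g)$ has a \emph{spacelike end} if:
\begin{itemize}
\item $M=\{\rho>0\}$ in a smooth four-dimensional space-time $(\hat M,\hat g)$, where $\rho$ is smooth, has timelike gradient and decreases to the future;
\item (\ref{conformal}) holds with $F$ smooth and positive for $\rho>0$;
\item every future-inextendible timelike curve of $M$ has an endpoint on $\rho=0$.
\end{itemize}
No symmetry or topology is prescribed.

Near a point $b$ of $\rho=0$, causal vectors satisfy
\begin{equation}\label{short}
|X|\le C|d\rho(X)| .
\end{equation}
Hence, for $p$ close to $b$, all future timelike curves of $M$ from $p$ stay in a $\hat g$-convex neighbourhood of $b$. Replacing longer and longer initial arcs of such a curve by $\hat g$-geodesics deforms it into a geodesic. The intermediate curves are timelike, and they lie in $M$ because $\rho$ is monotone along them. Thus:
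\begin{quote}
(H) Any two future timelike curves from $p$ with the same endpoint are homotopic through timelike curves of $M$ with fixed endpoints.
\end{quote}
In simply connected FLRW models, (H) holds for every $p$. This conformally invariant fact is proved for any interval of conformal time in \cite[Proposition 3.1]{sbierski}.

Now suppose that $M$, of either kind, has a continuous extension across its future end. We use Sbierski's boundary chart (\cite[Proposition 2.2]{proof}, recalled in \cite[section 2]{sbierski}), which exists for every globally hyperbolic $M$. It is a coordinate box $U\subset\tilde M$ about $y=(y^0,\mathbf y)=0$, together with a Lipschitz function $f(\mathbf y)$, $f(0)=0$, such that:
\begin{itemize}
\item $|\tilde g_{ij}-m_{ij}|<1/100$ on $U$;
\item $U_<=\{y^0<f(\mathbf y)\}$ lies in $M$, where $\partial_0$ is future-directed, and the graph of $f$ lies in the boundary of $M$;
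\item past-directed causal curves in $U$ that start in $U_<$ remain there.
\end{itemize}
Vectors with $|\mathbf X|<X^0/2$ are then timelike, and causal vectors satisfy $|\mathbf X|\le2|X^0|$.

We first compare the chronology of the chart with that of $M$, by the homotopy argument of \cite{schw}. Choose $d>0$ so small that (H) holds at $p=(-d,\mathbf 0)$ and that $\mathcal K=\{|y^0|\le d,\ |\mathbf y|\le3d\}$ lies in $U$. Put
\[
W=U_<\cap\{|y^0|<d/2,\ |\mathbf y|<d/4\}.
\]
Straight segments from $p$ to points of $W$ are timelike and lie in $U_<$.

Let a future timelike curve of $M$ join $y\in W$ to $y'\in W$, and prefix it with the segment from $p$ to $y$. By (H), the result is homotopic to the segment from $p$ to $y'$. The set of homotopy parameters for which the curve lies in $U_<$ is nonempty and open. It is also closed: such curves lie in $\mathcal K\cap U_<$, which is closed in $M$ because the graph of $f$ is disjoint from $M$. So the whole homotopy lies in $U_<$.

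\begin{lemma}\label{local}
Every future timelike curve of $M$ from $y\in W$ to $y'\in W$ lies in $U_<$. In particular, $y'^0-y^0\ge|\mathbf y'-\mathbf y|/2$.
\end{lemma}

Take a ball $B\subset\mathbb R^3$ about $\mathbf 0$, of radius less than $d/4$, on whose closure $|f|<d/4$. For $x\in B$, the vertical line $\gamma_x(s)=(s,x)$, $-d/4\le s<f(x)$, is timelike and future-inextendible in $M$. Let $P_x$ be its chronological past in $M$. Applying lemma \ref{local} to late points of two such lines gives
\begin{equation}\label{pasts}
P_x\subset P_{x'}\quad\Longrightarrow\quad f(x')-f(x)\ge|x'-x|/2 .
\end{equation}
A continuous real function on a three-dimensional ball cannot be injective, so every ball contains distinct points with $f(x)=f(x')$. Together with (\ref{pasts}), this proves:

\begin{lemma}\label{incomparable}
The map $x\mapsto P_x$ is injective. Every ball in $B$ contains points $x,x'$ such that neither of $P_x$, $P_{x'}$ contains the other.
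\end{lemma}

In a closed model without horizon every $P_x$ is all of $M$. These models therefore have no continuous extension, as found in \cite{sbierski}.

Finally, consider one of the functions $-\rho$ (spacelike end), or $\xi$, $v$ (no horizon). It increases strictly along each $\gamma_x$ to a limit independent of $x$, and it stays away from that limit on $\{-d/4\}\times\bar B$. Its late level sets are thus graphs $y^0=h(x)$ over $B$. Where the function is smooth its gradient is causal, so $h$ is smooth and $|\nabla h|\le2$. For a null gradient we also have $|\nabla h|\ge1/2$. It follows that the lift of a segment $[x,x']\subset B$ to a late level set of $\rho$ or $\xi$ satisfies
\begin{equation}\label{length}
g\mbox{-length}\le2|x-x'| .
\end{equation}

\section{Models without horizon\label{without}}

Let $k\le0$, assume a continuous extension, and place the origin $\xi=\chi=0$ at $p$. Then $u>0$ on $W$.

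The function $u$ increases along $\gamma_x$, and its supremum $u_\infty(x)$ is lower semicontinuous in $x$. If $u_\infty(x)=\infty$, then $P_x=M$. By lemma \ref{incomparable}, this happens for at most one $x$. Baire's theorem now gives a ball $B'\subset B$ on which $u_\infty$ is bounded. At late times on the lines over $B'$ we therefore have $\chi>0$ and
\begin{equation}\label{radius}
R(\xi)/C\le aS(\chi)\le R(\xi).
\end{equation}

In the coordinates (\ref{z}), each of these lines ends at a point of $\partial\mathcal C\setminus\{0\}$, so $\omega$ has a limit $\omega_x$ along it. Two lines with the same limit end on the same generator of $\partial\mathcal C$, and their pasts are nested. Lemma \ref{incomparable} thus provides $x,x'\in B'$ with $\omega_x\ne\omega_{x'}$. By (\ref{radius}), the lift of $[x,x']$ to a late slice of constant $\xi$ has length at least $R(\xi)/C$. Then (\ref{length}) shows that $R$ is bounded. This is a version of the obstruction used in \cite{sbierski,ling}.

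For a lower bound we use the null hypersurface $v=c$, with $c$ large. On it $\xi>c/2$, and over $B'$ it is a smooth graph $y^0=h(x)$ with $|\nabla h|\ge1/2$. Let $\mathcal S_\tau$ be the section of this graph by the plane $y^0=\tau$. It is a spacelike surface inside $v=c$, so its induced metric is the pull-back of $a^2S^2(\chi)\,d\omega^2$.

The map $\omega:\mathcal S_\tau\to\mathbb S^2$ is injective. Indeed, two points $y,y'$ with the same $\omega$ lie on one null generator, say with $y$ to the past of $y'$. Then $y$ chronologically precedes $y'+(\varepsilon,\mathbf 0)$ for all small $\varepsilon>0$. Since $y^0=y'^0$, lemma \ref{local} forces $y=y'$.

By (\ref{radius}), the $g$-area of $\mathcal S_\tau$ is therefore at most $4\pi\sup_{\xi>c/2}R^2$. Its Euclidean area is at most twice that. The coarea formula yields
\begin{equation}
\frac{|B'|}{2}\le\int_{B'}|\nabla h|\,d^3x=\int_{-d/4}^{d/4}\mathrm{Area}(\mathcal S_\tau)\,d\tau\le4\pi d\sup_{\xi>c/2}R^2 .
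\end{equation}
The left-hand side does not depend on $c$, so we have proved:

\begin{theorem}\label{thmA}
If an FLRW model without horizon has a continuous extension across $t_0$, then $k\le0$ and $0<\limsup R<\infty$.
\end{theorem}

\section{Small diamonds near a spacelike end\label{diamonds}}

Let $M$ have a spacelike end and a continuous extension across it. Small diamonds along $\gamma_0$ are then almost Minkowskian, a fact also exploited in \cite{le}. The difficulty is that the boost of $\gamma_0$ relative to the slices of constant $\rho$ is unknown and may diverge. We describe the same diamonds in two charts, uniformly in this boost, and compare the limits.

Let $\nu$ be the measure $F^4d\rho$. Consider its rescalings
\[
\nu_j(E)=C_j\,\nu(\rho_j+h_jE),\qquad C_j,h_j>0,\qquad \rho_j,h_j\to0,
\]
on an open interval $J$ whose compact subsets are eventually mapped into $\rho>0$. We call a weak limit $\nu_\infty$ on $J$ a \emph{tangent measure} if it is locally finite and gives positive mass to every open subinterval. Our aim is to find all tangent measures.

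It suffices to work on a compact subinterval of $J$ whose endpoints are not atoms. After an affine change of variable, this interval is $[0,1]$ and the rescaled variable is
\[
\sigma_j=\frac{\beta_j-\rho}{\beta_j-\alpha_j},\qquad 0<\alpha_j<\beta_j\to0 .
\]
Let $p_j,q_j$ be the points of $\gamma_0$ with $\rho=\beta_j,\alpha_j$. Write $I(x,x')=I^+(x)\cap I^-(x')$ and $\Delta_j=I(p_j,q_j)\cup\{p_j,q_j\}$. In Minkowski space put $\mathsf e=(1,\mathbf 0)$ and $D=I(0,\mathsf e)$.

\medskip\noindent\emph{The chart of the extension.} Make a linear change of $y$ that keeps the time axis and gives $\tilde g(0)=m$. Translate and dilate to obtain coordinates $Y_j$ with $p_j$ at $0$ and $q_j$ at $\mathsf e$. By continuity, a constant multiple of $\tilde g$ tends to $m$ uniformly on bounded sets. By lemma \ref{local} and the properties of $U$, for large $j$ the timelike curves of $M$ between points of $\Delta_j$ are exactly those in the ball $|Y_j|<10$.

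\medskip\noindent\emph{The conformal chart.} Let $b$ be the endpoint of $\gamma_0$ in $\hat M$. Fix a smooth $\hat g$-orthonormal frame near $b$, and let $z$ now denote the corresponding $\hat g$-normal coordinates at $p_j$. Uniformly in $j$ we have $|\hat g-m|\le C|z|^2$. The Gauss lemma gives $(\hat g-m)(z,\cdot)=0$. Subtracting from a vector $X$ its Euclidean projection on $z$, we get
\begin{equation}\label{gauss}
|(\hat g-m)(X,X)|\le C\,|z\wedge X|^2 .
\end{equation}

The vector $z(q_j)$ is timelike. Let $\ell_j$ be its Minkowski length and $\delta_j$ its Euclidean length. By (\ref{short}),
\begin{equation}\label{delta}
\delta_j\le C(\beta_j-\alpha_j)\to0 .
\end{equation}
Let $T_j$ be $\ell_j$ times a pure boost, chosen so that $T_j\mathsf e=z(q_j)$. Define coordinates $\zeta=Z_j$ by $z=T_j\zeta$. The singular values of $T_j$ are $\ell_j\Lambda_j,\ \ell_j,\ \ell_j,\ \ell_j/\Lambda_j$, where $\Lambda_j\ge1$ and $\ell_j\Lambda_j\le2\delta_j$. So $T_j$ stretches bivectors by at most $\ell_j^2\Lambda_j$, and (\ref{gauss}) gives
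\begin{equation}
|\ell_j^{-2}T_j^*\hat g-m|\le C\ell_j^2\Lambda_j^2\le C\delta_j^2\to0\qquad\mbox{on }|\zeta|\le10 .
\end{equation}
This holds however large $\Lambda_j$ is. For $\Lambda_j\to\infty$ the rescaling is a form of the Penrose limit \cite{penrose}.

For large $j$, a timelike curve from $p_j$ to $q_j$ inside $|\zeta|<10$ stays in $|\zeta|\le3$. By (H) and the argument of lemma \ref{local}, every timelike curve of $M$ from $p_j$ to $q_j$ does so. Conversely, timelike curves in this ball between points of $\Delta_j$ lie in $M$, since $\rho$ is monotone along them.

As a function of $\zeta$, $\sigma_j$ has second derivatives of order $\delta_j^2/(\beta_j-\alpha_j)$, which tends to zero by (\ref{delta}). Moreover $\sigma_j(0)=0$, $\sigma_j(\mathsf e)=1$, and $d\sigma_j(0)$ is timelike for $m$. Along a subsequence, $\sigma_j$ therefore converges in $C^1$ on the ball to
\[
\sigma=\zeta^0-\mathbf n\cdot\boldsymbol\zeta,\qquad|\mathbf n|\le1 .
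\]
In the coordinates $(\sigma_j,\boldsymbol\zeta)$, the volume measure of $g$ on $0\le\sigma_j\le1$ is a constant multiple of $(1+o(1))\,d\nu_j\,d^3\boldsymbol\zeta$, with uniform error. After division by that constant it converges weakly to
\begin{equation}\label{mu}
d\mu=d\nu_\infty(\sigma)\,d^3\boldsymbol\zeta .
\end{equation}
Every nonempty open subset of $D$ has positive $\mu$-measure. Light cones have zero $\mu$-measure, because they meet each hyperplane of constant $\sigma$ in a set of zero three-volume.

\medskip\noindent\emph{Comparison.} In either chart, the light cones lie between two constant cones that tend to the Minkowski cone. Suppose that the coordinates of $x_j,x_j'\in\Delta_j$ converge. Then $I(x_j,x_j')$ eventually contains any compact subset of the open Minkowski diamond between the limits. It is also eventually contained in any neighbourhood of the causal diamond between them. These two diamonds differ by parts of light cones, so the normalised volumes converge.

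Pass to a subsequence along which the closures of the bounded sets $\{(Z_j(x),Y_j(x)):x\in\Delta_j\}$ converge in Hausdorff distance. The limit $\Gamma$ lies in $\bar D\times\bar D$ and contains $(0,0)$ and $(\mathsf e,\mathsf e)$. Each of its two projections contains $D$. Computing the limit of $\mathrm{vol}_g\,I(x_j,x_j')/\mathrm{vol}_g\,\Delta_j$ in both charts, we find
\begin{equation}\label{volumes}
\frac{\mu(I(\zeta,\zeta'))}{\mu(D)}=\frac{|I(y,y')|}{|D|}\qquad\mbox{for all }(\zeta,y),(\zeta',y')\in\Gamma .
\end{equation}

Each side is positive exactly when its two points are chronologically ordered. Hence $\zeta\ll\zeta'$ if and only if $y\ll y'$. In particular, $\zeta\in D$ if and only if $y\in D$. A point of $D$ is determined by its chronological future in $D$. It follows that $\Gamma\cap(D\times D)$ is the graph of a bijection $\psi:D\to D$ preserving $\ll$ in both directions.

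By the theorems of Hawking, King and McCarthy \cite{HKM} and Malament \cite{malament}, such a bijection between smooth past- and future-distinguishing four-dimensional space-times is a smooth conformal diffeomorphism. Thus $\psi^*m=\Omega^2m$, with $\Omega$ smooth and positive.

By (\ref{volumes}), $\mu$ agrees with a fixed multiple of $\Omega^4d^4\zeta$ on all diamonds in $D$. Convolving both measures with the normalised indicator of a shrinking diamond shows that they coincide. By (\ref{mu}), $\Omega$ depends on $\sigma$ alone, and $\nu_\infty$ has density proportional to $\Omega^4$ on $(0,1)$.

Finally, $\Omega^2m$ is flat. Its trace-free Ricci tensor is $2\Omega$ times the trace-free part of
\[
\mathrm{Hess}_m(\Omega^{-1})=(\Omega^{-1})''\,d\sigma\otimes d\sigma .
\]
A nonzero multiple of $m$ cannot have rank one, so $(\Omega^{-1})''=0$. We have proved:

\begin{lemma}\label{tangent}
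Every tangent measure has the form $(A_0+A_1s)^{-4}ds$, with $A_0+A_1s>0$ on $J$.
\end{lemma}

\section{Models with horizon\label{with}}

We keep the assumptions of section \ref{diamonds} and derive conditions on $F$.

First, $F$ is bounded. Two vertical lines with the same endpoint in $\hat M$ have the same past, so by lemma \ref{incomparable} distinct lines $\gamma_x,\gamma_{x'}$ have distinct endpoints. The lifts of $[x,x']$ to late level sets of $\rho$ must cross a fixed coordinate shell around one of these endpoints. There $\hat g$ is uniformly positive on $\ker d\rho$. The lifts thus have $g$-length at least $F(\rho)/C$, and (\ref{length}) bounds $F$. This is the spacelike diameter mechanism of \cite{schw}.

To apply lemma \ref{tangent} we must produce tangent measures. For $0<h<c$, call the pair $(c,h)$ \emph{unbalanced} if
\[
\nu([c-h,c])/\nu([c,c+h])\notin[1/2,2].
\]
We claim that there is $\kappa>0$ such that no pair with $c$ small and $h\le\kappa c$ is unbalanced.

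Otherwise there are unbalanced pairs $(\rho_j,h_j)$ with $\rho_j\to0$ and $h_j/\rho_j\to0$. We improve them by the usual point-picking argument. Choose $n_j\to\infty$ with $n_jh_j/\rho_j\to0$. Whenever there is an unbalanced pair $(c,h)$ with $|c-\rho_j|\le n_jh_j$ and $h\le h_j/2$, replace $(\rho_j,h_j)$ by it. The centre moves in total by at most twice the initial value of $n_jh_j$, so it stays in a compact interval where $F$ is continuous and positive. Pairs with very small $h$ are balanced there, and the process stops.

Rescale $\nu$ by the final pairs, giving $[-1,1]$ unit mass. Inside $(-n_j,n_j)$, adjacent intervals of equal length at most $1/2$ have masses within a factor two. The mass of each fixed bounded interval is therefore bounded above and away from zero. A subsequence converges to a tangent measure on $J=\mathbb R$. In lemma \ref{tangent}, positivity on all of $\mathbb R$ forces $A_1=0$. The masses of $[-1,0]$ and $[0,1]$ then have ratio tending to one, although the pairs are unbalanced. This contradiction proves the claim.

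Now take any sequence $h_j\to0$. By the claim, the measures $\nu(h_j\,\cdot)/\nu([h_j,2h_j])$ are bounded above and away from zero on each compact interval in $(0,\infty)$. A subsequence converges to a tangent measure on $(0,\infty)$, for which $A_0,A_1\ge0$. Define
\begin{equation}
G(h)=\int_1^2F(hs)^4ds,\qquad Q(h)=\frac{G(2h)}{G(h)},\qquad
\hat Q(x)=\frac{\int_1^2(1+2xs)^{-4}ds}{\int_1^2(1+xs)^{-4}ds}.
\end{equation}
The function $\hat Q$ is continuous on $[0,\infty]$, with $\hat Q(0)=1$, $\hat Q(\infty)=1/16$ and $1/16<\hat Q<1$ in between. Along the subsequence, locally uniformly in $s>0$,
\begin{equation}\label{Q}
Q(sh_j)\to\hat Q(sx),\qquad x=A_1/A_0\in[0,\infty].
\end{equation}

All limit points of $Q(h)$ as $h\to0$ thus lie in $[1/16,1]$. If $\limsup Q<1$, then $G(2^{-n})$ grows geometrically, which is impossible for bounded $F$. Hence $Q(h_j')\to1$ for some $h_j'\to0$.

Suppose that $\liminf Q<\theta<1$, and let $h_j$ be the largest $h<h_j'$ with $Q(h)=\theta$. Then $Q\ge\theta$ on $[h_j,h_j']$, and (\ref{Q}) gives $\hat Q(x)=\theta$, so $0<x<\infty$. If $h_j'/h_j$ has a finite limit point $s$, then $\hat Q(sx)=1$, which is false. If $h_j'/h_j\to\infty$, then $\hat Q(sx)\ge\theta$ for all $s\ge1$, which contradicts $\hat Q(\infty)=1/16$.

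Therefore $Q\to1$. In particular $G(2^{-n})$ cannot decay geometrically, as it would if $F=O(\rho^\varepsilon)$.

\begin{theorem}\label{thmB}
If a space-time has a continuous extension across a spacelike end, then $F$ is bounded and $G(2h)/G(h)\to1$ as $h\to0$. In particular, there is no continuous extension if $F$ is unbounded, or if $F=O(\rho^\varepsilon)$ for some $\varepsilon>0$.
\end{theorem}

For an FLRW model with horizon $F=a$, and the theorem holds with any complete spatial slices. It also covers isotropic singularities \cite{goode} with compact slices, a smooth conformal metric, and a conformal factor that is a positive power of the time function.

\section{Lipschitz extensions\label{lipschitz}}

We return to FLRW models and adapt the holonomy method of \cite{holonomy} to arcs on a light cone. Suppose that $\tilde g$ is Lipschitz. The Christoffel symbols are then bounded on $W$. By Gr\"onwall's inequality, parallel transport and its inverse are uniformly bounded along curves in $W$ of bounded Euclidean length. This includes all causal curves in $W$. Also, $R$ is bounded by theorems \ref{thmA} and \ref{thmB}.

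By Rademacher's theorem, $f$ is differentiable at some $x\in B$. At $(f(x),x)$ choose a null vector $(1,\mathbf n)$ with $df(\mathbf n)\le0$. Consider null geodesics from $p'=(f(x)-\varepsilon,x)$ with initial velocity near $(1,\mathbf n)$. When parametrised by $y^0$, they have bounded coordinate acceleration. For small $\varepsilon$, they therefore reach the graph of $f$ before $y^0$ has increased by $2\varepsilon$.

Thus an open set of generators of the light cone of $p'$ stays in $W$ until $t_0$. Their affine tangents are bounded above and away from zero, so $\lambda$ has a finite limit. Take $p'$ as origin, and choose an arc $0\le\phi\le\phi_0$ of a great circle in this set of directions. Away from the vertex, the frame
\[
L=a^{-2}(\partial_\xi+\partial_\chi),\qquad N=\tfrac12(\partial_\xi-\partial_\chi),\qquad E=R^{-1}\partial_\phi
\]
is parallel along the generators. Hence it is bounded in the chart.

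Put $r=aS(\chi)$. On the cone,
\[
\alpha:=L(r)=\frac{dR}{d\lambda},\qquad\beta:=N(r)=\tfrac12a^2\alpha-aS'(\xi).
\]
The term $aS'(\xi)$ is bounded. With a horizon this holds because $a$ is bounded, and without one because $R$ and $S'/S$ are. Consequently $2\alpha\beta\ge-C|\alpha|$.

Along the arc at fixed $\lambda$, the connection is
\begin{equation}
\nabla_{\partial_\phi}L=\alpha E,\qquad\nabla_{\partial_\phi}N=\beta E,\qquad\nabla_{\partial_\phi}E=\beta L+\alpha N .
\end{equation}
Let $X$ be the parallel transport of $L$ from $\phi=0$. The component $X_E=g(X,E)$ satisfies
\begin{equation}
X_E''=2\alpha\beta X_E,\qquad X_E(0)=0,\qquad X_E'(0)=-\alpha .
\end{equation}
The coefficients do not depend on $\phi$. The explicit solution gives $|X_E|\ge|\alpha|\phi/2$ for $\phi\le(C|\alpha|)^{-1/2}$. For large $|\alpha|$, therefore, $|X_E|$ reaches $\frac12\sqrt{|\alpha|/C}$ on the arc. But the arcs have Euclidean length at most $CR$, so $X_E$ is uniformly bounded. It follows that $dR/d\lambda$ is bounded and that $R$ has a finite limit.

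Without a horizon, this limit is positive by theorem \ref{thmA}. With a horizon, a zero limit would give $a\le C\int_0^\rho a^2d\rho\le C\rho$, contrary to theorem \ref{thmB}. The converse was shown in section \ref{cones}. In a closed model without horizon there is no extension, and $a\sin\xi$ has no positive limit. We conclude:

\begin{theorem}\label{thmC}
An FLRW model with any smooth positive scale factor has a Lipschitz extension across $t_0$ if and only if $R$ has a positive finite limit and $dR/d\lambda$ is bounded.
\end{theorem}

\section{Strength and extendibility of milestones\label{strength}}

Let $t_0$ be finite, put $s=|t-t_0|$, and assume
\begin{equation}\label{puiseux}
a=c_0s^{\eta_0}+c_1s^{\eta_1}+\cdots,\qquad\eta_0<\eta_1<\cdots,\qquad c_0>0,\quad c_1\ne0 .
\end{equation}
As usual, the expansion is assumed to be differentiable term by term. For a pure power we set $\eta_1=\infty$. Writing $\asymp$ for equality of orders of magnitude, the cases are as follows:

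\begin{itemize}
\item $\eta_0<0$: there is a horizon and $a$ is unbounded. Theorem \ref{thmB} excludes continuous extensions.

\item $\eta_0=0$: there is a horizon and $F\to c_0$, so a continuous extension exists. Since $|dF/d\rho|\asymp s^{\eta_1-1}$, theorem \ref{thmC} allows a Lipschitz one exactly when $\eta_1\ge1$.

\item $0<\eta_0<1$: there is a horizon and $F\asymp\rho^{\eta_0/(1-\eta_0)}$. Theorem \ref{thmB} excludes continuous extensions.

\item $\eta_0=1$: there is no horizon, and $\xi=-c_0^{-1}\ln s+\mathrm{const}+o(1)$. For $k=0$ we have $R\asymp s|\ln s|$, and for $k=-1$ we have $R\asymp s^{1-1/c_0}$. Theorem \ref{thmA} leaves only $k=-1$, $c_0=1$. In that case $F=ae^\xi$ has a positive finite limit, so a continuous extension exists. Moreover $dF/ds=e^\xi(da/ds-1)$ and $d\rho/ds\asymp s$, whence $|dF/d\rho|\asymp s^{\eta_1-3}$. A Lipschitz extension exists exactly when $\eta_1\ge3$.

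\item $\eta_0>1$: there is no horizon and $\xi\asymp s^{1-\eta_0}$. Then $R\to0$ for $k=0$ and $R\to\infty$ for $k=-1$. Theorem \ref{thmA} excludes continuous extensions for every $k$.
\end{itemize}

Table \ref{table} collects these results. Its last two columns give the strengths found along timelike geodesics in \cite[table 5]{FL}.

\begin{table}[h]
\caption{\label{table}Existence of extensions across $t_0$ and strength of the singularity.}
\begin{center}
\begin{tabular}{llllllll}
\br
$\eta_0$&$\eta_1$&$k$&$c_0$&\textbf{Continuous}&\textbf{Lipschitz}&Tipler&Kr\'olak\\
\mr
$(-\infty,0)$&any&any&any&No&No&Strong&Strong\\
$0$&$(0,1)$&any&any&Yes&No&Weak&Strong\\
$0$&$[1,\infty]$&any&any&Yes&Yes&Weak&Weak\\
$(0,1)$&any&any&any&No&No&Strong&Strong\\
$1$&any&$0,1$&any&No&No&Strong&Strong\\
$1$&any&$-1$&$\ne1$&No&No&Strong&Strong\\
$1$&$(1,3)$&$-1$&$1$&Yes&No&Weak&Strong\\
$1$&$[3,\infty]$&$-1$&$1$&Yes&Yes&Weak&Weak\\
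$(1,\infty)$&any&any&any&No&No&Strong&Strong\\
\br
\end{tabular}
\end{center}
\end{table}

\begin{theorem}\label{thmD}
A model of the form (\ref{puiseux}) has a continuous extension across $t_0$ if and only if it is Tipler weak in the classification of \cite{FL}. It has a Lipschitz extension if and only if it is Kr\'olak weak.
\end{theorem}

The expansion can be replaced by an energy condition. Suppose that near $t_0$ the total density $\mathcal E$ and pressure $\mathcal P$ satisfy
\begin{equation}\label{energy}
-\mathcal E\le\mathcal P\le w\,\mathcal E
\end{equation}
for some constant $w\ge0$. The dominant energy condition is the case $w=1$. Let primes denote $d/d\xi$, and put $\mathcal H=a'/a$ and $n=(1+3w)/2$. The Friedmann equations turn (\ref{energy}) into
\[
-n(\mathcal H^2+k)\le\mathcal H'\le\mathcal H^2+k .
\]
Leaving aside closed models without horizon, we obtain
\begin{equation}
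\left(\frac{dR}{d\lambda}\right)'=-\frac{S(\xi)}{a}\,(\mathcal H^2+k-\mathcal H')\le0,\qquad(a^n)''\ge-n^2k\,a^n .
\end{equation}

By the first inequality, $R$ is concave in $\lambda$ and has a limit in $[0,\infty]$. Theorem \ref{thmA} then settles the case without horizon. With a horizon, theorem \ref{thmB} excludes an extension if $R\to\infty$. If instead $R\to0$, the second inequality shows that $a^n+C\rho^2$ is a convex function of $\rho$ vanishing at $\rho=0$. Hence $a=O(\rho^{1/n})$, and theorem \ref{thmB} applies again.

\begin{theorem}\label{thmE}
An FLRW model satisfying (\ref{energy}) has a continuous extension across $t_0$ if and only if $R$ has a positive finite limit. For models without horizon, the same holds under the null energy condition $\mathcal E+\mathcal P\ge0$ alone.
\end{theorem}

\section{Conclusions\label{conclusions}}

For Puiseux milestones, the two notions of strength used in \cite{FL} correspond exactly to two regularity classes of the metric. Tipler strength means that there is no continuous extension, and Kr\'olak strength that there is no Lipschitz extension.

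In particular, the flat dust, radiation and $\Lambda$CDM universes have no continuous extension of any kind. Theorem \ref{thmB} applies at their big bang, and $R$ is unbounded towards their future. Every proper extension must cross one of these two ends \cite[Lemma 2.17]{schw}.

In the continuous column of table \ref{table}, the positive entries were known \cite{GL}. The negative entries with $\eta_0\ge1$ and $k=1$, with $\eta_0>1$ and $k=-1$, and with $\eta_0=1$, $k=-1$, $c_0<1$ are due to Sbierski \cite{sbierski}. The big rip entry rests on his spacelike diameter idea, and for flat slices $\mathbb R\times\mathbb T^2$ it also follows from a theorem of Gunara \cite{gunara}.

The essentially new entries are $0<\eta_0<1$ for every $k$, the flat models with $\eta_0\ge1$, and the open models with $\eta_0=1$, $c_0>1$. The first of these lowers the regularity in the cosmological theorem of \cite{holonomy} from Lipschitz to continuous, for power laws in four dimensions. Some restriction on the dimension is necessary, since two-dimensional big bangs extend continuously \cite{GL,sbierski}.

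Theorem \ref{thmC} supplies the sharp thresholds $\eta_1=1$ and $\eta_1=3$. Thus the Lipschitz extendibility of Milne-like models, mentioned in a footnote of \cite{lingmilne}, holds within the class (\ref{puiseux}) only for $\eta_1\ge3$.

For completely arbitrary scale factors, theorems \ref{thmA} and \ref{thmB} give necessary conditions that we have not shown to be sufficient. They leave undecided some models in which $R$ oscillates boundedly, and some with a horizon in which $a$ vanishes more slowly than any power, such as $a=1/|\ln s|$. None of these satisfies (\ref{puiseux}) or (\ref{energy}).

\end{document}
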